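\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\allowdisplaybreaks

\begin{document}
\sloppy
\title[Semi-self-similar coagulation]{Semi-self-similar coagulation and the failure of the scaling hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The scaling hypothesis for Smoluchowski's coagulation equation predicts that, for homogeneous kernels of degree less than one, solutions with light tails approach a self-similar profile. In this paper we disprove it for the inverse power kernels $2(xy)^{-\alpha}$ with $\alpha$ sufficiently large, although these kernels are analytic, strictly positive and have a unique self-similar profile. The counterexamples include monodisperse initial data and smooth positive densities. A power law multiplied by a log-periodic function serves as a Lyapunov weight, which shows that cluster sizes stay close to an almost geometric sequence for all times. We also construct solutions with a discrete but no continuous scale invariance. They are related to self-similar solutions as semistable laws are to stable laws.
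\end{abstract}

\maketitle

\section{Introduction}

Smoluchowski's coagulation equation is the basic mean-field model for clusters that grow by binary merging, as in aerosols, colloids and polymers. If clusters of sizes $x$ and $y$ merge at rate $K(x,y)$, their size distribution evolves according to
\begin{equation}\label{smol}
\begin{split}
\frac{\partial}{\partial t}\,n(x,t)={}&\frac12\int_0^xK(x-y,y)\,n(x-y,t)\,n(y,t)\,dy\\
&-n(x,t)\int_0^\infty K(x,y)\,n(y,t)\,dy.
\end{split}
\end{equation}
Suppose that $K$ is homogeneous of degree $\gamma<1$. The \emph{scaling hypothesis} states that a solution of finite mass, with initial data that decay fast enough, satisfies
\begin{equation}\label{hyp}
L(t)^2\,n(L(t)x,t)\to\Phi(x)\quad\text{ as }t\to\infty,
\end{equation}
where $L(t)$ is a multiple of $t^{1/(1-\gamma)}$ and $\Phi$ is the profile of a self-similar solution of the same mass. It goes back to \cite{FW,vDE} and is a central open problem for \eqref{smol}; we refer to \cite{Ald,BLL,Ley} for surveys. Profiles exist for wide classes of kernels \cite{EMR,FL}. Convergence is known for the constant kernel \cite{MP1} and for small bounded perturbations of it \cite{CT}.

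Oscillations have been found in more degenerate situations. For the diagonal kernel, which only merges clusters of equal size, solutions in general do not become self-similar \cite{LNV}. For kernels supported near the diagonal, combined with fragmentation, Bonacini, Niethammer and Vel\'azquez \cite{BNV} proved the stability of peaks located on a geometric sequence. Formal and numerical evidence for instabilities when $\gamma=1$ is given in \cite{HNV}. For the solvable kernels, Menon and Pego \cite{MP2} constructed scaling-periodic solutions, in which the oscillation is carried by a heavy tail of the initial data. We are not aware of an earlier counterexample to \eqref{hyp} with a continuous, strictly positive kernel and compactly supported initial data.

Our aim is to give such a counterexample within the classical family
\begin{equation}\label{kernel}
K(x,y)=2(xy)^{-\alpha},\qquad\gamma=-2\alpha.
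\end{equation}
For these kernels Lauren\c{c}ot \cite{Lau} proved that the self-similar profile of given mass is unique. We show that for all sufficiently large $\alpha$ there are solutions which converge neither to this profile nor to any other, whatever the choice of $L(t)$. One of them is the solution that starts from clusters of size one. In contrast to the kernels of \cite{BNV,LNV}, the kernel \eqref{kernel} permanently creates clusters between the peaks, and the main task is to show that this dispersion never accumulates.

There is a parallel with semistable laws. Kern, Lage and Meerschaert \cite{KLM} pass from fractional to semi-fractional derivatives by replacing a power law with
\begin{equation}\label{logper}
r^{-\beta}\theta(\log r)=\sum_{k=-\infty}^\infty c_k\,r^{-\beta+ik\tilde c},\qquad\tilde c=\frac{2\pi\beta}{\log c},
\end{equation}
where $\theta$ is $\log(c^{1/\beta})$-periodic. Only the dilations by powers of $c^{1/\beta}$ survive as symmetries, and complex powers detect the loss of the others. We use complex powers in the same way: the obstruction to \eqref{hyp} is a moment of complex order. Our Lyapunov weight is also a power times a log-periodic function, and the number of clusters in our special solutions has exactly the form \eqref{logper}. An ingredient of the proof is that merging two clusters of one peak averages their deviations from the peak. This is the mechanism behind \cite{BNV}.

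In Section 2 we introduce an intrinsic time, a renormalization map and the weights. In Section 3 we show that the map has an invariant set of nearly monodisperse distributions. The failure of the scaling hypothesis follows in Section 4. Finally, in Section 5 a fixed point of the map gives a solution which is invariant only under a discrete group of dilations.

\section{Coagulation with inverse power kernels}

Throughout, $K$ is the kernel \eqref{kernel} with $\alpha\geq2$, and
$$\rho(x):=x^{-\alpha},\qquad\beta:=\frac1{1+2\alpha},\qquad w(x):=x^{-2\alpha}+x^2.$$
All measures live on $(0,\infty)$, and $\la\varphi,f\ra=\int\varphi\,df$. For a non-negative measure $f$ we call $|f|:=\la1,f\ra$ its \emph{number} and $\la x,f\ra$ its \emph{mass}. Let $E$ be the Banach space of signed measures $f$ for which $wf$ has finite total variation, with this total variation as the norm.

\subsection{Solutions and intrinsic time}

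\begin{defi}
Let $F\in E$ be non-negative and non-zero. A \emph{solution} with initial value $F$ is a measurable family $(n_t)_{t\geq0}$ of non-negative measures, locally bounded in $E$, such that
$$\la\varphi,n_t\ra=\la\varphi,F\ra+\int_0^t\iint\frac{\varphi(x+y)-\varphi(x)-\varphi(y)}{(xy)^{\alpha}}\,n_u(dx)\,n_u(dy)\,du$$
for all $t\geq0$ and all bounded measurable $\varphi$.
\end{defi}

Clusters of size $x$ disappear at rate $2\rho(x)\la\rho,n_t\ra$. We therefore use the \emph{intrinsic time} $\tau=2\int_0^t\la\rho,n_u\ra\,du$ and write $f_\tau=n_t$. Variation of constants gives $n_t\geq e^{-\tau\rho}F$, so that $\tau$ increases strictly, and turns the equation into
\begin{equation}\label{mild}
f_\tau=e^{-\tau\rho}F+\int_0^\tau e^{-(\tau-\sigma)\rho}\,G_\sigma\,d\sigma,\qquad
G_\tau:=\frac{(\rho f_\tau)\ast(\rho f_\tau)}{2M(\tau)},
\end{equation}
where $M(\tau):=\la\rho,f_\tau\ra$. The original time is recovered as
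\begin{equation}\label{realtime}
t(\tau)=\int_0^\tau\frac{d\sigma}{2M(\sigma)}.
\end{equation}
Well-posedness is covered by the theory of Norris \cite{Nor}. We include a short proof together with the estimates that we need.

\begin{lemma}\label{basic}
For each $F$ as above there is a unique solution. It conserves mass, and \eqref{realtime} is a bijection of $[0,\infty)$. Moreover, the following holds.
\begin{enumerate}
\item[(a)] $|f_\tau|=|F|-\frac12\int_0^\tau M(\sigma)\,d\sigma$.
\item[(b)] If $0\leq\varphi\leq Cw$ is non-increasing, then $\frac{d}{d\tau}\la\varphi,f_\tau\ra\leq-\frac12\la\varphi\rho,f_\tau\ra$ almost everywhere.
\item[(c)] $\la x^2,f_\tau\ra\leq\la x^2,F\ra+\tau\la1+x^{-2\alpha},F\ra$.
\item[(d)] If $|F|=1$, then $\la x^{-2\alpha},f_\tau\ra\leq16\tau^{-2}$ and $M(\tau)\leq4/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(x+y)^{-2\alpha}\leq(xy)^{-\alpha}$, we have $w(x+y)\rho(x)\rho(y)\leq Cw(x)w(y)$. Hence $f\mapsto(\rho f)\ast(\rho f)/\la\rho,f\ra$ is locally Lipschitz on the subset of $E$ where $\la\rho,f\ra>0$. Multiplication by $e^{-\tau\rho}$ is a strongly continuous positive contraction semigroup on $E$. Picard iteration thus gives a unique local solution of \eqref{mild}, which is non-negative. By Fubini's theorem,
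\begin{equation}\label{balance}
\la\varphi,f_\tau\ra+\int_0^\tau\la\varphi\rho,f_\sigma\ra\,d\sigma=\la\varphi,F\ra+\int_0^\tau\la\varphi,G_\sigma\ra\,d\sigma\quad\text{ for }0\leq\varphi\leq Cw.
\end{equation}
The choices $\varphi=x$ and $\varphi=1$ give conservation of mass and (a). For non-increasing $\varphi$ we have $\varphi(x+y)\leq\frac12(\varphi(x)+\varphi(y))$, which gives (b). For $\varphi=x^2$ the Cauchy--Schwarz inequality and (b) yield
$$\frac{d}{d\tau}\la x^2,f_\tau\ra=\frac{\la x\rho,f_\tau\ra^2}{M(\tau)}\leq\la x^{2-\alpha},f_\tau\ra\leq\la1+x^{-2\alpha},F\ra,$$
which is (c). Thus $f_\tau$ is bounded in $E$ on bounded intervals. Also $M$ is bounded above by (b), and $M(\tau)\geq\la\rho e^{-\tau\rho},F\ra>0$. Hence the solution is global and \eqref{realtime} is a bijection.

Finally, let $|F|=1$ and $P(\tau)=\la x^{-2\alpha},f_\tau\ra$. By (b) and H\"older's inequality we get $P'\leq-\frac12P^{3/2}$, and so $P(\tau)\leq16\tau^{-2}$. Since $M^2\leq P$, this proves (d).
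\end{proof}

\subsection{The renormalization map}

For $L>0$ define the mass preserving dilation $D_L$ by $\la\varphi,D_Lf\ra=L^{-1}\la\varphi(L\,\cdot),f\ra$. If $(n_t)$ is a solution, then so is
\begin{equation}\label{scaling}
t\mapsto D_L\,n_{L^{-1/\beta}t}.
\end{equation}
We fix the parameters
$$\eps:=2^{-\alpha},\qquad T:=\alpha^2,\qquad h:=\alpha^{-4},\qquad\eta:=\eps^{0.95},\qquad\zeta:=\eps^{1.05}.$$
For large $\alpha$, an intrinsic time interval of length $T$ is long enough for almost all clusters of size $1$ to react, and too short for most clusters of size $2$.

\begin{defi}
Let $F\in E$ be a probability measure of mass one and let $f_\tau$ solve \eqref{mild}. We define
$$c(F):=\frac1{|f_T|}\quad\text{ and }\quad\cR F:=D_{1/c(F)}f_T.$$
Then $\cR F$ is again a probability measure of mass one.
\end{defi}

\subsection{A log-periodic weight}

We measure the distance from the monodisperse state with two weights. The first is
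$$Q(x):=(x-1)^2+36\left(x-\tfrac98\right)_+^2.$$
It satisfies
\begin{equation}\label{Qhalf}
Q(x/2)\leq\tfrac14Q(x)\quad\text{ for all }x\geq\tfrac54.
\end{equation}
Indeed, for $x\leq2$ we have $Q(x/2)\leq\frac9{64}\leq\frac14Q(x)$, and for $x\geq2$ the inequality holds term by term.

The second weight is the continuous function $H$ which equals $(x-1)^4$ on $[1,\frac54]$, is affine on $[\frac54,\frac43]$, vanishes on $[\frac43,2]$, and is extended to $(0,\infty)$ by
\begin{equation}\label{Hhalf}
H(x/2)=\tfrac14H(x).
\end{equation}
In other words, $H(x)=x^2\vartheta(\log x)$ with a $\log2$-periodic function $\vartheta$. Note that $H(x)=(x-1)_+^4$ on $[\frac23,\frac54]$. Both weights $W\in\{Q,H\}$ are locally Lipschitz and satisfy, with an absolute constant $C$,
\begin{equation}\label{Wbounds}
W(x)\leq C(1+x^2)\quad\text{ and }\quad|W'(x)|\leq C|x-1|\quad\text{ almost everywhere.}
\end{equation}

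\begin{defi}\label{class}
Let $\cK$ be the set of probability measures $F$ of mass one with
$$\la Q,F\ra\leq\eta,\qquad\la H,F\ra\leq\zeta,\qquad F\left(\left(0,\tfrac{1+h}2\right)\right)\leq\eps^2,\qquad\la x^{-2\alpha},F\ra\leq9^\alpha.$$
\end{defi}

\begin{remark}
The two thresholds lie on opposite sides of $\eps$ for the following reason. In each cycle a fraction of about $\eps$ of the clusters merges with a partner of twice their size, so the variance cannot be expected to stay below $\eps$. On the other hand, clusters slightly above a peak react only after the peak has been used up. If their number exceeded $\eps$, they would pair with each other and keep their deviation. The weight $H$ sees these clusters at every scale, but it vanishes at the sizes $3\cdot2^k$ created by the mixed pairs.
\end{remark}

\section{Doubling cycles}

From now on $\alpha$ is larger than an absolute constant. We write $O(B)$ for a quantity bounded by $CB$ and $O^*(B)$ for a quantity bounded by $C\alpha^CB$, where $C$ is an absolute constant. In particular, all estimates are uniform in $F\in\cK$ and $\tau\in[0,T]$. Let $J:=[1-h,1+h]$.

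\begin{theorem}\label{cycle}
For all sufficiently large $\alpha$ the map $\cR$ sends $\cK$ into itself. For $F\in\cK$ and $\tau\in[0,T]$ we have $c(F)=2+O^*(\eta)$,
\begin{equation}\label{Mlower}
M(\tau)\geq\max\left\{\tfrac12e^{-\tau},\tfrac13\eps\right\},
\end{equation}
and
\begin{equation}\label{shape}
\begin{split}
|f_\tau|&=\tfrac12(1+e^{-\tau})+O(1/\alpha),\\
\la x1_J,f_\tau\ra&=e^{-\tau}+O(1/\alpha),\\
\la x1_{2J},f_\tau\ra&=1-e^{-\tau}+O(1/\alpha).
\end{split}
\end{equation}
\end{theorem}

To prove Theorem \ref{cycle} we sort the clusters by their history and count the reactions between the different types. We fix $F\in\cK$ for the rest of this section.

\subsection{Types of clusters}

We split the complement of $J$ into
\begin{gather*}
I_0=\left(0,\tfrac{1+h}2\right),\quad I_1=\left[\tfrac{1+h}2,\tfrac58\right],\quad I_2=\left(\tfrac58,1-h\right),\\
I_3=\left(1+h,\tfrac54\right],\quad I_4=\left(\tfrac54,\infty\right).
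\end{gather*}
Since $Q\geq h^2$ outside $J$ and $H\geq h^4/4$ on $I_1\cup I_3$, Definition \ref{class} gives
\begin{equation}\label{zones}
F(I_0)\leq\eps^2,\qquad F(I_1\cup I_3)=O^*(\zeta),\qquad F(J^c)=O^*(\eta).
\end{equation}
For $x\in J$ we have $|\rho(x)-1|\leq2\alpha|x-1|\leq2\alpha^{-3}$. Hence for $\tau\leq T$
\begin{equation}\label{corerate}
\rho(x)e^{-\tau\rho(x)}=e^{-\tau}\left(1+O(\alpha^3|x-1|)\right)=e^{-\tau}\left(1+O(1/\alpha)\right).
\end{equation}

According to \eqref{mild} we can write $f_\tau=a_\tau+s_\tau+b_\tau+r_\tau$ with the non-negative measures
\begin{align*}
a_\tau&:=e^{-\tau\rho}F|_J,&b_\tau&:=\int_0^\tau e^{-(\tau-\sigma)\rho}\,G^a_\sigma\,d\sigma,\\
s_\tau&:=e^{-\tau\rho}F|_{J^c},&r_\tau&:=\int_0^\tau e^{-(\tau-\sigma)\rho}\,(G_\sigma-G^a_\sigma)\,d\sigma,
\end{align*}
where $G^a_\sigma=(\rho a_\sigma)\ast(\rho a_\sigma)/(2M(\sigma))$. Thus the types $a$ and $s$ are the initial clusters inside and outside $J$. Type $b$ consists of the products of two $a$-clusters and is supported in $2J$. Type $r$ consists of all other products. For each type $u$ put
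$$M^u(\tau):=\la\rho,u_\tau\ra\quad\text{ and }\quad m^u:=\int_0^T\rho\,u_\tau\,d\tau.$$
The measure $m^u$ records the sizes of the $u$-clusters that react up to time $T$. In particular,
\begin{equation}\label{once}
m^a+m^s+a_T+s_T=F.
\end{equation}

The reactions up to time $T$ are described by the symmetric measure
$$\pi(dx,dy):=\int_0^T\frac{\rho(x)f_\tau(dx)\,\rho(y)f_\tau(dy)}{2M(\tau)}\,d\tau,$$
whose image under $(x,y)\mapsto x+y$ is $\int_0^TG_\tau\,d\tau$. Inserting the decomposition of $f_\tau$ into both factors splits $\pi$ according to the types of the two partners. By the \emph{number} of reactions of a certain kind we mean the total measure of the corresponding part of $\pi$. We will use three counting rules.
\begin{enumerate}
\item[(C1)] The part of $\pi$ whose first partner has type $u$ has first marginal $\frac12m^u$. Hence the number of reactions involving a $u$-cluster of size in $B$ is at most $m^u(B)$.
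\item[(C2)] Since $r_0=0$, the number of reactions with $x+y\in B$ is at least $m^r(B)$.
\item[(C3)] The number of reactions involving a cluster of size less than $\ell$ is at most $\int_0^T\la\rho1_{(0,\ell)},f_\tau\ra\,d\tau\leq2F((0,\ell))$, by Lemma \ref{basic}(b).
\end{enumerate}

\begin{lemma}\label{counts}
For $\tau\leq T$ we have $M^b(\tau)\leq2\eps$, $|m^b|=O^*(\eps)$ and
$$|s_\tau|+|r_\tau|+|m^s|+|m^r|=O^*(\eta).$$
Further, $c(F)=2+O^*(\eta)$, and \eqref{Mlower} and \eqref{shape} hold.
\end{lemma}

\begin{proof}
On $2J$ we have $\rho\leq2\eps$. Since $|b_\tau|\leq1$, this gives the claims on $M^b$ and $m^b$. Next,
$$\frac{d}{d\tau}\left(|s_\tau|+|r_\tau|\right)=-M^s-M^r+\frac{M^2-(M^a)^2}{2M}\leq-M^s-M^r+M-M^a=M^b,$$
so that $|s_\tau|+|r_\tau|\leq F(J^c)+|m^b|=O^*(\eta)$. Clearly $|m^s|\leq F(J^c)$. On $I_4$ we have $\rho\leq(4/5)^\alpha\leq\eps^{0.32}$, and therefore
\begin{equation}\label{far}
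(m^s+m^r)(I_4)=O^*(\eps^{0.32}\eta).
\end{equation}
A reaction with $x+y\leq\frac54$ has a partner smaller than $\frac23$. Hence (C2) and (C3) give $m^r((0,\frac54])\leq2F((0,\frac23))=O^*(\eta)$, and so $|m^r|=O^*(\eta)$.

Now $\int_0^\tau M\,d\sigma=|a_0|-|a_\tau|+O^*(\eta)$, and Lemma \ref{basic}(a) yields
$$|f_\tau|=\tfrac12(1+|a_\tau|)+O^*(\eta)\quad\text{ and }\quad|b_\tau|=\tfrac12(1-|a_\tau|)+O^*(\eta).$$
By \eqref{zones} and \eqref{corerate}, both $|a_\tau|$ and $M^a(\tau)$ equal $e^{-\tau}(1+O(1/\alpha))$. This gives the formulas for $c(F)$ and $|f_\tau|$, as well as $M\geq\frac12e^{-\tau}$. It also shows that $a_\tau$ and $b_\tau$ have masses $e^{-\tau}+O(1/\alpha)$ and $1-e^{-\tau}+O(1/\alpha)$. As the total mass is one, \eqref{shape} follows. Finally, Jensen's inequality gives
$$M(\tau)\geq|f_\tau|^{1+\alpha}\geq\left(\tfrac12-O^*(\eta)\right)^{1+\alpha}\geq\tfrac13\eps,$$
which completes the proof of \eqref{Mlower}.
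\end{proof}

\subsection{Regular and exceptional reactions}

We write $\pi=\pi_1+\pi_2+\pi_3+\pi_*$, where, with the partners in either order,
\begin{itemize}
\item $\pi_1$ consists of the reactions of an $a$-cluster with an $a$-cluster, or with an $s$-cluster of size in $I_1\cup I_2\cup I_3$;
\item $\pi_2$ consists of the reactions of a $b$-cluster with an $a$-cluster, or with an $s$-cluster of size in $I_3$;
\item $\pi_3$ consists of the reactions of two $b$-clusters.
\end{itemize}
The remaining reactions form $\pi_*$ and are called \emph{exceptional}.

\begin{lemma}\label{except}
We have $\iint\left(1+(x+y)^2\right)\pi_*(dx,dy)=O^*(\eps^{1.1})$.
\end{lemma}

\begin{proof}
By symmetry, the reactions with $\max\{x,y\}>3$ contribute at most
$$5\int_0^T\int_{(3,\infty)}x^{2-\alpha}f_\tau(dx)\,d\tau\leq45\,T\,3^{-\alpha}=O^*(\eps^{1.5}).$$
For the other reactions the integrand is bounded, so it suffices to estimate the number of exceptional reactions. Each of them is of at least one of the following five kinds.

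(i) \emph{One partner has size in $I_0$.} By (C3) the number is at most $2\eps^2$.

(ii) \emph{One partner has type $s$ or $r$ and size in $I_4$.} By (C1) and \eqref{far} the number is $O^*(\eps^{1.27})$.

(iii) \emph{Both partners have type $s$ and sizes in $I_1\cup I_2\cup I_3$.} Put $M_j(\tau)=\int_{I_j}\rho e^{-\tau\rho}\,dF$. The number in question is at most $\frac32\sum_{j=1}^3\int_0^TM_j^2/M\,d\tau$. For $j=1,2$ we have $\rho\geq1$ on $I_j$. The Cauchy--Schwarz inequality and $M\geq\frac12e^{-\tau}$ give
$$\int_0^T\frac{M_j^2}{M}\,d\tau\leq2F(I_j)\int_{I_j}\frac{\rho^2}{2\rho-1}\,dF\leq2F(I_j)^2\sup_{I_j}\rho.$$
On $I_1$ we have $\rho\leq\eps^{-1}$, and on $I_2$ we have $\rho\leq(8/5)^\alpha\leq\eps^{-0.68}$. By \eqref{zones} the two bounds are $O^*(\eps^{1.1})$ and $O^*(\eps^{1.22})$. For $j=3$ we use $M_3\leq F(I_3)$ and $M\geq\eps/3$, which give $O^*(\zeta^2/\eps)=O^*(\eps^{1.1})$.

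(iv) \emph{One partner has type $b$, and the other has type $s$ and size in $I_1\cup I_2$.} The number is
\begin{align*}
\int_0^T\frac{(M_1+M_2)M^b}{M}\,d\tau&\leq4\eps\int_{I_1\cup I_2}\int_0^T\rho\,e^{-(\rho-1)\tau}\,d\tau\,dF\\
&\leq4\eps(1+T)F(J^c)=O^*(\eps\eta).
\end{align*}

(v) \emph{One partner has type $r$ and size at most $\frac54$.} By (C1) and (C2) it suffices to count the reactions with $x+y\leq\frac54$. Unless such a reaction is of kind (i), both sizes lie in $(\frac12,\frac34)$, so that both partners have type $s$ or $r$. If both have type $s$, it is of kind (iii). The remaining ones number at most $m^r((0,\frac34))$. By (C2) this is bounded by the number of reactions with $x+y<\frac34$, all of which are of kind (i). Altogether we get $O^*(\eps^{1.1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycle}]
In view of Lemma \ref{counts}, it only remains to show that $\cR F\in\cK$. Let $W\in\{Q,H\}$ and write $z=(x+y)/2$. Dropping the factor $e^{-(T-\sigma)\rho}$ in \eqref{mild}, we obtain
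\begin{equation}\label{start}
\la W(\cdot/2),f_T\ra\leq\la W(\cdot/2),a_T+s_T\ra+\iint W(z)\,d\pi.
\end{equation}

We begin with the surviving initial clusters. For $H$ we apply \eqref{Hhalf}. For $Q$ we apply \eqref{Qhalf} on $I_4$. On $(0,\frac54]$ we use $Q(x/2)\leq1$ and note that the number of survivors there is at most $e^{-T/2}+F(I_3)$. Thus
\begin{equation}\label{surv}
\begin{split}
\la Q(\cdot/2),a_T+s_T\ra&\leq\tfrac14\la Q,a_T+s_T\ra+O^*(\zeta),\\
\la H(\cdot/2),a_T+s_T\ra&=\tfrac14\la H,a_T+s_T\ra.
\end{split}
\end{equation}

Next we consider $\pi_1$. For these reactions $x,y\leq\frac54$ and $\frac23\leq z\leq\frac98+\frac h2$, and $z>\frac98$ requires a partner in $I_3$. Put $u=x-1$ and $v=y-1$. Since $(p+q)^4\leq2p^4+2q^4+14p^2q^2$, we have
\begin{equation}\label{pointwise}
\begin{split}
Q(z)&\leq\tfrac14\left(Q(x)+Q(y)\right)+\tfrac12uv+1_{I_3}(x)+1_{I_3}(y),\\
H(z)&\leq\tfrac1{16}(u_++v_+)^4\leq\tfrac18\left(H(x)+H(y)\right)+u^2v^2.
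\end{split}
\end{equation}
The mixed terms are small because the two partners are chosen independently. To be precise, let $g^a_\tau=\rho a_\tau$ and let $g'_\tau$ be the restriction of $\rho s_\tau$ to $I_1\cup I_2\cup I_3$. Then
$$\pi_1=\int_0^T\frac{g^a_\tau\otimes g^a_\tau+g'_\tau\otimes g^a_\tau+g^a_\tau\otimes g'_\tau}{2M(\tau)}\,d\tau,$$
and for $j=1,2$ it follows from \eqref{once} that
$$\left|\iint u^jv^j\,d\pi_1\right|\leq\sup_{\tau\leq T}\frac{|\la(x-1)^j,g^a_\tau\ra|}{M(\tau)}\,\la|x-1|^j,F\ra.$$
Since $F$ has mean one, $|\int_J(x-1)\,dF|=|\int_{J^c}(x-1)\,dF|\leq\eta/h$. Together with \eqref{corerate} and \eqref{Mlower}, this shows that the supremum is $O^*(\eta)$ for both values of $j$. The last factor is at most $\eta^{j/2}$. Integrating \eqref{pointwise} and using (C1), we get
\begin{equation}\label{pi1}
\begin{split}
\iint Q(z)\,d\pi_1&\leq\tfrac14\la Q,m^a+m^s\ra+O^*(\zeta),\\
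\iint H(z)\,d\pi_1&\leq\tfrac18\la H,m^a+m^s\ra+O^*(\eta^2).
\end{split}
\end{equation}

The number of reactions in $\pi_2+\pi_3$ is at most $|m^b|$, and their sizes are bounded. Hence they contribute $O^*(\eps)$ to the integral of $Q$. For $\pi_2$ we have $z\in[\frac43,2]$, where $H$ vanishes. For $\pi_3$ we use that $H$ is convex on $2J$. By \eqref{Hhalf} and \eqref{pi1} we have $\la H,b_\tau\ra\leq4\iint H(z)\,d\pi_1=O^*(\zeta)$, and therefore
$$\iint H(z)\,d\pi_3\leq\tfrac12\la H,m^b\ra\leq\eps T\sup_{\tau\leq T}\la H,b_\tau\ra=O^*(\eps\zeta).$$
By \eqref{Wbounds} and Lemma \ref{except}, the exceptional reactions contribute $O^*(\eps^{1.1})$ for either weight. We insert all this into \eqref{start}, along with \eqref{surv} and \eqref{pi1}. In view of \eqref{once} we arrive at
\begin{equation}\label{contract}
\la Q(\cdot/2),f_T\ra\leq\tfrac14\eta+O^*(\eps),\qquad\la H(\cdot/2),f_T\ra\leq\tfrac14\zeta+O^*(\eps^{1.1}).
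\end{equation}

We now replace the factor $2$ by $c=c(F)$. Write $x/c=(1+\xi)p$ with $p=x/2$ and $\xi=2/c-1=O^*(\eta)$. By \eqref{Wbounds},
$$|W(x/c)-W(x/2)|\leq C|\xi|\,p\left(|p-1|+|\xi|p\right).$$
The first estimate in \eqref{contract} gives $\la(p-1)^2,f_T\ra\leq\eta$. By the Cauchy--Schwarz inequality, the integral of the right-hand side with respect to $f_T$ is thus $O^*(\eta^{3/2})=O^*(\eps^{1.4})$. Since $\la W,\cR F\ra=c\,\la W(\cdot/c),f_T\ra$, we conclude that
$$\la Q,\cR F\ra\leq\tfrac12\eta+O^*(\eps)\leq\eta\quad\text{ and }\quad\la H,\cR F\ra\leq\tfrac12\zeta+O^*(\eps^{1.1})\leq\zeta$$
for all sufficiently large $\alpha$.

For the third condition in Definition \ref{class} we apply Lemma \ref{basic}(b) to the indicator of $(0,1+2h)$, on which $\rho\geq\frac23$. This gives
$$\cR F(I_0)\leq c\,f_T((0,1+2h))\leq3e^{-T/3}\leq\eps^2.$$
Finally, Lemma \ref{basic}(d) yields $\la x^{-2\alpha},\cR F\ra\leq16\,c^{1+2\alpha}T^{-2}\leq9^\alpha$. Hence $\cR F\in\cK$.
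\end{proof}

\section{Failure of the scaling hypothesis}

For a solution $(n_t)$ of mass one we consider the number of clusters and the modulus of a moment of complex order,
$$N(t):=|n_t|\quad\text{ and }\quad\chi(t):=\left|\int_0^\infty x^{1+i\omega}\,n_t(dx)\right|\quad\text{ with }\omega:=\frac{\pi}{\log2},$$
where $\pi$ now denotes the usual constant. The quantity $\chi$ is unchanged by the dilations $D_L$. It therefore tests \eqref{hyp} for all scaling functions at once.

\begin{theorem}\label{main}
For every $\kappa\in(0,\frac14)$ there is $\alpha_0$ such that for all $\alpha\geq\alpha_0$ the solution with any initial value $F\in\cK$ satisfies
\begin{align}
\liminf_{t\to\infty}\chi(t)&\leq\kappa,&\limsup_{t\to\infty}\chi(t)&\geq1-\kappa,\label{chi}\\
\liminf_{t\to\infty}t^\beta N(t)&\leq\tfrac12+\kappa,&\limsup_{t\to\infty}t^\beta N(t)&\geq1-\kappa.\label{number}
\end{align}
In particular, there is no function $L(t)>0$ for which the rescaled mass distributions $x\,(D_{1/L(t)}n_t)(dx)$ converge weakly to a probability measure on $(0,\infty)$. Thus the scaling hypothesis fails for the kernel \eqref{kernel}.
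\end{theorem}

\begin{proof}
By Theorem \ref{cycle}, all iterates $F_k=\cR^kF$ belong to $\cK$. Let $f^{(k)}_\tau$ solve \eqref{mild} with initial value $F_k$, and let $t^{(k)}(\tau)$ be the corresponding time \eqref{realtime}. Put $L_0=1$ and $L_{k+1}=c(F_k)L_k$, and define
$$t_k(\tau):=\sum_{j=0}^{k-1}L_j^{1/\beta}\,t^{(j)}(T)+L_k^{1/\beta}\,t^{(k)}(\tau)\quad\text{ for }\tau\in[0,T].$$
By \eqref{scaling}, uniqueness and induction on $k$,
\begin{equation}\label{glue}
n_{t_k(\tau)}=D_{L_k}f^{(k)}_\tau.
\end{equation}
Lemma \ref{basic}(d) and \eqref{Mlower} give
$$\frac{\tau^2}{16}\leq t^{(k)}(\tau)\leq\min\left\{e^\tau,\frac{2T}{\eps}\right\}.$$
In particular, $t_k(\tau)\to\infty$ as $k\to\infty$.

We have $x^{i\omega}=1+O(h)$ on $J$ and $x^{i\omega}=-1+O(h)$ on $2J$. Hence \eqref{shape} and \eqref{glue} yield
$$\chi(t_k(\tau))=|2e^{-\tau}-1|+O(1/\alpha)$$
uniformly in $k$. The choices $\tau=\log2$ and $\tau=0$ prove \eqref{chi}.

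Since $c(F_j)^{1/\beta}\geq\eps^{-2}$, we get
$$L_k^{-1/\beta}\,t_k(0)\leq\frac{2T}{\eps}\sum_{j=1}^\infty\eps^{2j}\leq1,$$
and therefore
\begin{equation}\label{clock}
\left(\tau^2/16\right)^\beta\leq\frac{t_k(\tau)^\beta}{L_k}\leq\left(1+e^\tau\right)^\beta.
\end{equation}
For fixed $\tau>0$ both bounds tend to $1$ as $\alpha\to\infty$. As $N(t_k(\tau))=|f^{(k)}_\tau|/L_k$, it follows from \eqref{shape} that
$$t_k(\tau)^\beta\,N(t_k(\tau))\to\tfrac12(1+e^{-\tau})\quad\text{ as }\alpha\to\infty,$$
uniformly in $k$ and $F$. Choosing one large and one small value of $\tau$, depending only on $\kappa$, we obtain \eqref{number}.

Finally, if the rescaled mass distributions converged weakly to a probability measure $\mu$ on $(0,\infty)$, then $\chi(t)$ would converge to $|\int x^{i\omega}\,d\mu|$. This contradicts \eqref{chi}.
\end{proof}

Vague convergence to a profile of the same mass already implies weak convergence of the mass distributions. Hence Theorem \ref{main} excludes \eqref{hyp} in this weak sense, and also in $L^1(x\,dx)$.

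\begin{example}
The Dirac measure $F=\delta_1$ belongs to $\cK$. The corresponding solution lives on the positive integers, so Theorem \ref{main} applies to the discrete coagulation equations with monodisperse initial data. For fixed $k\geq1$ we have $L_k\to2^k$ as $\alpha\to\infty$. Since $N$ is non-increasing, \eqref{shape} and \eqref{clock} show that
$$\lim_{\alpha\to\infty}N(R^{1/\beta})=2^{-k}\quad\text{ for }2^{k-1}<R<2^k.$$
Up to a factor $\frac12$, this is the tail of the L\'evy measure $\sum_j2^{-j}\delta_{2^j}$ of the St.\ Petersburg limit law \cite{ML}, the standard example of a semistable law which is not stable.
\end{example}

\begin{example}
The phenomenon does not depend on lattice initial data. Let $F_0$ be a probability measure of mass one with a smooth density supported in $[1-\eps,1+\eps]$. It satisfies the four inequalities in Definition \ref{class} strictly. Hence, for any probability measure $F_1\in E$ of mass one, $(1-p)F_0+pF_1$ belongs to $\cK$ if $p>0$ is small. If $F_1$ is a suitably normalized dilate of $e^{-x-1/x}\,dx$, we obtain initial densities which are smooth, strictly positive and exponentially decaying.
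\end{example}

\section{Semi-self-similar solutions}

We now show that the oscillations of Theorem \ref{main} also occur in an exactly periodic form. The following notion is modeled on semistability.

\begin{defi}
Let $(n_t)_{t>0}$ be a family of measures which is a solution on $[t_0,\infty)$ for every $t_0>0$. Given $c>1$, we call it \emph{semi-self-similar} with ratio $c$ if
$$n_{c^{1/\beta}t}=D_c\,n_t\quad\text{ for all }t>0.$$
It is \emph{self-similar} if this holds for every $c>1$.
\end{defi}

We obtain such a solution from a fixed point argument, as was done for self-similar solutions in \cite{EMR,FL}.

\begin{theorem}\label{periodic}
Let $\kappa\in(0,\frac14)$. For all sufficiently large $\alpha$ there is a semi-self-similar solution of mass one with ratio $c=2+O^*(\eta)$ which is not self-similar. Its number of clusters is
$$N(t)=t^{-\beta}\theta(\log t)\quad\text{ for all }t>0,$$
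where $\theta$ is positive, continuously differentiable and $\log(c^{1/\beta})$-periodic, with $\min\theta\leq\frac12+\kappa$ and $\max\theta\geq1-\kappa$.
\end{theorem}

\begin{proof}
The set $\cK$ is non-empty, convex and bounded in $E$. In particular it is tight, and $x$ is uniformly integrable on it. The four functionals in Definition \ref{class} are lower semicontinuous. Hence $\cK$ is compact for weak convergence on $(0,\infty)$.

To see that $\cR$ is continuous, let $F_j\to F$ weakly in $\cK$ and let $f^j_\tau$ be the corresponding solutions of \eqref{mild}. By Lemma \ref{basic} they are bounded in $E$, uniformly in $j$ and $\tau\in[0,T]$. By \eqref{balance} they are uniformly Lipschitz in $\tau$ with respect to total variation. By the theorems of Prokhorov and Arzel\`a--Ascoli, every subsequence has a further subsequence along which $f^j_\tau$ converges weakly for all $\tau\in[0,T]$. The bound on $\la x^{-2\alpha},f^j_\tau\ra$ makes $\rho$ uniformly integrable, so the measures $\rho f^j_\tau$ converge weakly as well. Their total measures are bounded below by \eqref{Mlower}. Thus the limit is bounded in $E$ and satisfies \eqref{balance} for all bounded continuous $\varphi$. By uniqueness it is the solution with initial value $F$. It follows that $f^j_T\to f_T$, hence $c(F_j)\to c(F)$ and $\cR F_j\to\cR F$.

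By Theorem \ref{cycle} and the Schauder--Tychonoff theorem there is $F\in\cK$ with $\cR F=F$. Let $(\tilde n_t)_{t\geq0}$ be the solution starting from $F$, and put $c=c(F)$, $q=c^{1/\beta}$ and $t_1=t(T)$. Then $\tilde n_{t_1}=D_cF$. By \eqref{scaling} and uniqueness we get $\tilde n_{t_1+qt}=D_c\tilde n_t$ for all $t\geq0$. With $t_*=t_1/(q-1)$, the family $n_t:=\tilde n_{t-t_*}$ therefore satisfies
$$n_{qt}=D_c\,n_t\quad\text{ for all }t\geq t_*.$$
This relation extends $n_t$ to all $t>0$, and by \eqref{scaling} the extension is a solution.

Since $N(qt)=q^{-\beta}N(t)$, the function $\theta(y)=e^{\beta y}N(e^y)$ is $\log q$-periodic. It is continuously differentiable because $N'(t)=-\la\rho,n_t\ra^2$. The bounds on its extrema follow from \eqref{number} applied to $\tilde n$. In particular $\theta$ is not constant, whereas it would be constant for a self-similar solution.
\end{proof}

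\begin{remark}
Since $N$ is non-increasing, $\theta$ is a smooth admissible function of index $\beta$ in the sense of \cite{KLM}. Hence $N$ is the tail of the L\'evy measure of a $(c^{1/\beta},c)$-semistable law on the half-line, and it has an expansion \eqref{logper} with $c_k\neq0$ for some $k\neq0$. The power law $N(t)=c_0t^{-\beta}$ predicted by the scaling hypothesis corresponds to the stable case.
\end{remark}

\begin{remark}
Our method requires $\alpha$ to be large, and we have not tried to estimate the threshold. It makes no assertion about kernels of moderate degree, such as the Brownian kernel. We also leave open whether the solutions of Theorem \ref{main} approach a semi-self-similar solution, and whether the self-similar solution of \cite{Lau} is locally unstable for large $\alpha$.
\end{remark}

\end{document}
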